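\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}^*}
\newcommand{\Z}{\mathbb{Z}^*}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}

\title[Tori with polynomial decay for NLW]{Full dimensional invariant tori with polynomial decay for the 1-dimensional nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the 1-dimensional nonlinear wave equation with external parameters has linearly stable full dimensional invariant tori with actions $I_n\sim n^{-M}$, for every $M>4$ and almost every prescribed frequency. For this equation, this answers a question of Kuksin. The KAM iteration is carried out in $\ell^p$ norms with $p<1/2$, and the frequencies are selected step by step instead of being subject to a Diophantine condition.
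\end{abstract}

\maketitle

\section{Introduction and main result}

We study the nonlinear wave equation (NLW)
\begin{equation}\label{nlw}
u_{tt}=u_{xx}-V*u-f(u),\qquad x\in[0,\pi],\qquad u(t,0)=u(t,\pi)=0.
\end{equation}
Here $f$ is odd, real analytic near the origin and $f(u)=O(u^3)$; the model case is $f(u)=u^3$. For $u=\sum_{n\in\N}u_n\sin nx$ we set $V*u=\sum_n V_nu_n\sin nx$, where the external parameters $V_n>-1$ form a bounded sequence. The complex coordinates and the actions are
\[
z_n=u_n-\ii\dot u_n/\mu_n,\qquad I_n=\tfrac12\mu_n|z_n|^2,\qquad \mu_n=\sqrt{n^2+V_n}.
\]
Fix $0\le\gamma_0<\gamma_1$. The frequencies will be $n+\omega_n$, with $\omega$ in
\[
\Pi=\prod_{n\in\N}[\gamma_0/n,\gamma_1/n],
\]
which carries the product of the normalized Lebesgue measures.

\begin{defn}
A \emph{profile of exponent $s$} is a sequence $b_n=n^{-s}e^{-\psi(n)}$, where $\psi:[0,\infty)\to[0,\infty)$ is concave and nondecreasing. We write $\|z\|_b=\sup_n|z_n|/b_n$.
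\end{defn}

\begin{defn}
A \emph{full dimensional invariant torus} with frequency $\lambda$ is the image of a continuous injective map $Z:\mathbb T^{\N}\to H^1_0\times L^2$ such that $t\mapsto Z(\theta+\lambda t)$ solves \eqref{nlw} for every $\theta$. It is \emph{linearly stable} if, along each of these solutions, every solution of the linearized equation satisfies $\|\delta z(t)\|_b\le C(1+|t|)\|\delta z(0)\|_b$, where $b$ is the profile under consideration.
\end{defn}

Linear growth has to be allowed, because neighboring tori have different frequencies. Our main result is the following.

\begin{thm}\label{main}
There is a set $\Pi_*\subset\Pi$ of full measure with the following property. Let $\omega\in\Pi_*$ and $M>4$. For every sufficiently small $\epsilon>0$ there is $V$, with $V_n=2n\omega_n+\omega_n^2+O(\epsilon^2)$, such that \eqref{nlw} has a full dimensional invariant torus $\mathcal E$ satisfying:
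\begin{enumerate}
\item at every point of $\mathcal E$ and for every $n$,
\[
I_n=\epsilon^2n^{-M}\bigl(1+O(\epsilon^2)\bigr);
\]
\item the frequency on $\mathcal E$ is $(n+\omega_n)_{n\in\N}$;
\item $\mathcal E$ is linearly stable, for the profile $b_n=n^{-(M+1)/2}$.
\end{enumerate}
The error terms are uniform in $n$ and on $\mathcal E$.
\end{thm}

In particular $V_n\in[0,1]$ if $0<\gamma_0<\gamma_1\le 2/5$. The points of $\mathcal E$ belong to $H^r\times H^{r-1}$ only for $r<M/2$. Theorem \ref{main} is a special case of the next statement, in which one set of frequencies serves for all amplitudes.

\begin{thm}\label{general}
There is a set $\Pi_*\subset\Pi$ of full measure such that for each $\omega\in\Pi_*$ and $s>5/2$ there are $\epsilon_*,C>0$ with the following property. Let $b$ be a profile of exponent $s$, and let $\xi$ be a positive sequence with $\epsilon:=\|\xi\|_b\le\epsilon_*$. Then there is $V$ with $|V_n-2n\omega_n-\omega_n^2|\le C\epsilon^2$ for which \eqref{nlw} has a linearly stable full dimensional invariant torus with frequency $(n+\omega_n)_{n\in\N}$, and on this torus
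\[
|z_n(\theta)-\xi_ne^{\ii\theta_n}|\le C\epsilon^3b_n,\qquad n\in\N,\quad\theta\in\mathbb T^{\N}.
\]
\end{thm}

The sequences $e^{-rn^\eta}$ ($0<\eta<1$) and $e^{-r\ln^\eta n}$ ($\eta>1$) are comparable to profiles, so these rates are covered as well.

Almost periodic solutions of non-integrable Hamiltonian PDEs were first obtained by Bourgain \cite{B96} and P\"oschel \cite{P02} as limits of quasi-periodic ones, with extremely fast decay of the actions. Kuksin \cite[Problem 7.1]{K04} asked whether full dimensional tori can exist with $I_n\sim n^{-C}$ for some $C>0$. For the nonlinear Schr\"odinger equation (NLS) with a convolution potential, Bourgain \cite{B05} reached $I_n\sim e^{-r\sqrt{|n|}}$. This was extended to $e^{-r|n|^\eta}$, $0<\eta<1$, in \cite{CLSY} (see also \cite{BMP21}), and to $e^{-r\ln^\eta|n|}$, $\eta>2$, by Cong \cite{C24}.

The work closest to ours is that of Cong and Yuan \cite{CY}. They treated \eqref{nlw} with $f(u)=u^3$, $[\gamma_0,\gamma_1]=[0,1]$ and $I_n\sim e^{-2rn^\eta}$, $0<\eta<1$. Cong, Li and Wu \cite{CLW} obtained the rate of \cite{C24} for the Klein--Gordon equation on the circle. All these rates are faster than every power. Finite regularity was reached by Biasco, Massetti and Procesi \cite{BMP23}, for tori supported on a sparse set of modes. For NLS without parameters, infinite dimensional and then full dimensional tori were constructed in \cite{BGR,BP}, with very fast decaying amplitudes.

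In the negative direction, Tong and Li \cite{TL} recently constructed a potential for the quintic NLS which satisfies Bourgain's Diophantine condition, and for which a fixed relative neighborhood of a polynomially decaying torus contains no invariant torus. To our knowledge, Theorem \ref{main} is the first existence result with two-sided polynomial bounds on all the actions.

With polynomial weights, a Diophantine condition of product type costs a fixed power of $n$ at each KAM step, and this loss cannot be repeated indefinitely. We avoid it by means of three devices.

First, we sum the $p$-th powers of the coefficients, with $p<1/2$. At each step the frequency is confined to a cell of size $\rho$, on which the coefficients have fixed bounds. We pass to a random subcell of size $\rho'$ and remove the terms whose divisors exceed $\rho'$. The other terms are kept. Each of them survives with probability about $\rho'/\rho$, so their sum decreases on average. Fractional moments of small divisors are familiar from localization theory \cite{AM}, and they are used for a single normal form step in \cite{TL}.

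Second, the highest mode in a monomial contributes no decay, so it cannot be summed over. We group the terms into weighted shifts, in the spirit of the T\"oplitz structures of \cite{EK}. As in \cite{P96}, the asymptotics $\omega_n=O(1/n)$ allow all large modes to be treated at once.

Third, we regard the frequency as a dynamical variable and absorb the normal form terms into it. This is a variant of the use of frequencies as parameters and of modifying terms \cite{M67,P01}. It allows every $p<1/2$, and it makes $\Pi_*$ independent of the amplitudes.

\begin{rem}
We do not prove that the exponent $4$ is optimal, and we expect the threshold to be $3$. Heuristically, the modes of size about $N$ form about $N^{2d-1}$ resonances of order $2d$. If $|z_n|\sim n^{-s}$, each has relative width about $N^{-ds}$, as for a pendulum. The total is small for all $d$ only if $s\ge2$, that is, $M=2s-1\ge3$. We leave the range $M\le4$ open. Note also that $\Pi_*$ is defined recursively. We make no claim for an individual frequency satisfying the nonresonance conditions of \cite{CY}.
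\end{rem}

\section{KAM Theorem}

\subsection{Some notations and the norm of the perturbation}

Let $\Z=\mathbb Z\setminus\{0\}$. The variables are $z=(z_a)_{a\in\Z}$ and $w=(w_n)_{n\in\N}\in\ell^\infty$. We put $w_{-n}=-w_n$, $\lambda_a=\lambda_a(w)=a+w_a$ and $\|z\|_b=\sup_a|z_a|/b_{|a|}$. A point is \emph{real} if $z_{-a}=\bar z_a$ and $w$ is real. We consider systems
\begin{equation}\label{sys}
\dot z_a=\ii\bigl(\lambda_a(w)z_a+X_a(z,w)\bigr),\qquad \dot w_a=\ii Y_a(z,w),\qquad a\in\Z.
\end{equation}
The equations are understood coordinatewise. The $X_a$ and $Y_a$ are power series in $z$ whose coefficients are holomorphic in $w$ and real for real $w$. For such a series $g$, let $g^*$ be obtained by exchanging $z_a$ and $z_{-a}$ for all $a$.

\begin{defn}
The pair $P=(X,Y)$ is a \emph{perturbation} if
\begin{itemize}
\item[(R)] $X_a^*=-X_{-a}$ and $Y_a^*=-Y_a=Y_{-a}$;
\item[(M)] each monomial $z_{a_1}\cdots z_{a_q}$ of $X_a$ has odd degree $q\ge3$ and satisfies $|a_1|+\dots+|a_q|\ge|a|$, and each monomial of $Y_a$ has even degree at least $2$.
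\end{itemize}
A pair $T=(F,G)$ is a \emph{generator} if it satisfies (M), $F_a^*=F_{-a}$ and $G_a^*=G_a=-G_{-a}$.
\end{defn}

At real points $g^*=\bar g$. Hence \eqref{sys} and the maps $\mathrm{id}+T$ preserve real points.

Fix $s>5/2$. Choose $0<\sigma<1/20$ so small that the numbers
\[
p=\tfrac12-2\sigma,\qquad \alpha=\tfrac12-\sigma,\qquad \beta=\bigl(\tfrac14+\sigma\bigr)/p,\qquad \tau=\sigma/8
\]
satisfy
\begin{equation}\label{summ}
(s-\beta)p>1.
\end{equation}
This is possible because $\beta+1/p\to5/2$ as $\sigma\to0$. For a small $\rho_0>0$, put $\rho_k=\rho_0^{(1+\tau)^k}$ for $k\ge-1$. For $k\ge0$ put
\[
\kappa_k=\frac{\rho_{k+1}}{\rho_k}=\rho_k^\tau,\qquad N_k=\frac1{\rho_{k+1}},\qquad K_k=\ln^2\frac1{\rho_k},\qquad R_k=4+\frac1{k+1}.
\]
In Sections 2 and 4, the constants $C,c>0$ and the required smallness of $\rho_0$ depend only on $s,\sigma,\gamma_0,\gamma_1$. We use freely that $(k+2)^2/\ln(1/\rho_k)$ and $K_k\rho_k^c$ tend to $0$ with $\rho_0$, uniformly in $k$.

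The \emph{weights of step $k$} are
\[
v_a=R_k|a|^{-s}\max(1,\rho_{k-1}|a|)^\beta,\qquad h_a=\max(1,|a|/N_k).
\]
For a monomial $m=z_{a_1}\cdots z_{a_q}$ let $|m|=\prod_iv_{a_i}$. Since $v_n$ is nonincreasing and $n^sv_n$ is nondecreasing,
\begin{equation}\label{chi}
v_{a'}/v_a\le\chi(a,a'):=\max(1,|a/a'|^s),\qquad \chi(a,a'')\le\chi(a,a')\chi(a',a'').
\end{equation}

\begin{defn}
Let $\cO\subset\ell^\infty$ be open. An \emph{atom} $(c,\phi,m)$ consists of an injective map $\phi$ from a set $A\subset\Z$ of \emph{rows} into $\Z$, bounded holomorphic functions $(c_a)_{a\in A}$ on $\cO$, and one monomial $m$ of even degree at least $2$. It represents the vector with components
\[
c_a(w)\,m(z)\,z_{\phi(a)}\quad(a\in A),\qquad 0\quad(a\notin A).
\]
It is \emph{diagonal} if $\phi(a)=a$ on $A$. Put $\tilde c_a=h_a\,\chi(a,\phi(a))\sup_\cO|c_a|$ and
\[
[c]=\begin{cases}
\ \sup_{a\in A}\tilde c_a^{\,p}&\text{if the atom is diagonal},\\[1mm]
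\ \sup_{E\subset A,\ \#E\le N_k}\bigl(\sum_{a\in E}\tilde c_a^{\,2p}\bigr)^{1/2}&\text{otherwise}.
\end{cases}
\]
The \emph{size} of the atom is $[c]\,|m|^p$. We define $\|X\|$ as the infimum of the total size over all decompositions of $X$ into countably many atoms. We define $\|Y\|$ as the same infimum over the decompositions of $(Y_az_a)_a$ into diagonal atoms. The components of a generator are measured in the same way.
\end{defn}

These quantities are subadditive and homogeneous of degree $p$. A series with summable norms converges, as one sees by concatenating decompositions. In both cases $\sup_a\tilde c_a^{\,p}\le[c]$. Deleting rows does not increase the size of an atom, so deleting any set of monomials from each component does not increase the norm.

We next define nested finite partitions of $\Pi$ into \emph{cells}. Start from $\Pi$. To obtain the cells of level $k$, cut each side of length $L>\rho_k$ of each previous cell into $\lceil L/\rho_k\rceil$ equal intervals. All sides of a cell $Q$ of level $k$ then have length at most $\rho_k$, and those of index $n\le1/\rho_k$ have length at least $c\rho_k$. Let $\cO_r(Q)$ be the open complex $r$-neighborhood of $Q$ in $\ell^\infty$. We set
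\[
\|P\|_k=\|X\|+\rho_k^{-p}\|Y\|,
\]
computed on $\cO_{\rho_k}(Q)$ with the weights of step $k$.

\begin{lem}\label{eval}
Let $(X,Y)$ satisfy {\rm(M)} and have finite norms on $\cO$. Let $b$ be a profile of exponent $s$. For $\|z\|_b<4$ and $w\in\cO$ the series converge absolutely, define holomorphic maps, and satisfy
\[
\|X(z,w)\|_b\le\|X\|^{1/p}\|z\|_b^3,\qquad |Y_a(z,w)|\le\|Y\|^{1/p}\|z\|_b^2/h_a .
\]
If $z$ carries the product topology and $w$ the norm topology, then each $X_a$ is continuous, and $Y$ is continuous with values in $\ell^\infty$.
\end{lem}

\begin{proof}
We may delete from the atoms all rows which violate (M). We have $|z_j|\le\frac14\|z\|_b\,v_je^{-\psi(|j|)}$ and $|\phi(a)|^{-s}\le\chi(a,\phi(a))|a|^{-s}$. Since $\psi$ is subadditive and nondecreasing, (M) gives
\[
|c_a\,m\,z_{\phi(a)}|\le\tilde c_a|m|\,\|z\|_b^3\,b_{|a|}.
\]
Now sum over the atoms and use $\sum_i x_i\le(\sum_i x_i^p)^{1/p}$. The bound for $Y$ is proved in the same way. The sums converge uniformly, which gives the remaining assertions.
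\end{proof}

\begin{thm}\label{kam}
Let $\rho_0$ be sufficiently small, and let $P$ be a perturbation on $\cO_{\rho_0}(\Pi)$ with $\|P\|_0\le\rho_0^\alpha$. There is a Borel set $\Pi'\subset\Pi$ with $\operatorname{meas}(\Pi\setminus\Pi')\le\rho_0^{\sigma\tau/4}$ such that, for every $\omega\in\Pi'$ and every profile $b$ of exponent $s$, there is a holomorphic map $\zeta\mapsto(U(\zeta),W(\zeta))$ on $\{\|\zeta\|_b<2\}$ with the following properties.
\begin{enumerate}
\item It takes real points to real points, its coordinates are continuous in the product topology, and
\[
\|U(\zeta)-\zeta\|_b\le\|\zeta\|_b^3,\qquad |W_n(\zeta)-\omega_n|\le\|\zeta\|_b^2/n.
\]
\item Let $\zeta$ be real and $\zeta_a(t)=e^{\ii\lambda_a(\omega)t}\zeta_a$. Then $t\mapsto(U,W)(\zeta(t))$ solves \eqref{sys}.
\item Every solution of the linearization of \eqref{sys} along this curve with $\delta w(0)=0$ satisfies $\|\delta z(t)\|_b\le C(\rho_0^{-1}+|t|)\|\delta z(0)\|_b$.
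\end{enumerate}
\end{thm}

\subsection{Derivation of the homological equations}

We describe the step from $k$ to $k+1$. We omit the index $k$, and write $\rho'$ and $N'$ for $\rho_{k+1}$ and $N_{k+1}$. Let $Q$ be a cell of level $k$, and let $P=(X,Y)$ be a perturbation with
\begin{equation}\label{hyp}
\|P\|_k\le\rho^\alpha .
\end{equation}
Let $Q'\subset Q$ be a cell of level $k+1$.

Put $D_0=\sum_a\lambda_az_a\partial_{z_a}$. For a perturbation $S=(X^S,Y^S)$, let $D_S$ be the derivation with $D_Sz_a=X^S_a$ and $D_Sc(w)=dc(w)[Y^S]$. The vector field of \eqref{sys} is $\ii(D_0+D_P)$. Let $T=(F,G)$ be a generator and $\Phi=\mathrm{id}+T$. The condition that $\Phi$ carry the system with perturbation $P_+$ into the one with perturbation $P$ reads
\begin{align*}
(D_0+D_{P_+})(z_a+F_a)&=(\lambda_a+G_a)(z_a+F_a)+X_a\circ\Phi,\\
(D_0+D_{P_+})(w_a+G_a)&=Y_a\circ\Phi .
\end{align*}
With $GF=(G_aF_a)_a$, this is
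\begin{equation}\label{conj}
P_++D_{P_+}T=P\circ\Phi+(GF,0)-\mathcal LT,
\end{equation}
where
\[
\mathcal LT=\bigl((D_0-\lambda_a)F_a-G_az_a,\ D_0G_a\bigr)_a .
\]

Let $(e_n)_{n\in\N}$ be the standard basis and $e_{-n}=-e_n$. Put $\ell(z_{a_1}\cdots z_{a_q})=\sum_ie_{a_i}$. To the row $a$ of an atom we attach the integer vector
\[
\ell_a=\ell(m)+e_{\phi(a)}-e_a .
\]
It depends only on $a$ and on the monomial $mz_{\phi(a)}$, and $|\ell_a|_1$ is even. The operator $D_0-\lambda_a$ multiplies this monomial by $\ell_a\cdot\lambda$. We call $\ell\ne0$ \emph{resonant} for $Q'$ if
\[
\inf_{w\in Q'}|\ell\cdot\lambda(w)|<5K\rho' .
\]

Now split
\[
P=P^{\rm hi}+P^{\rm nor}+P^{\rm res}+P^{\rm non}.
\]
The part $P^{\rm hi}$ consists of the atoms with $\deg m>K$. The rows of the other atoms have $|\ell_a|_1\le2K$. They go to $P^{\rm nor}$ if $\ell_a=0$, to $P^{\rm res}$ if $\ell_a$ is resonant, and to $P^{\rm non}$ otherwise. This splitting does not depend on the decomposition into atoms. Each part is a perturbation, since the symmetry in (R) changes $\ell_a$ into $-\ell_a$. Monomials with $\ell=0$ are invariant under $*$, so (R) gives $Y^{\rm nor}=0$. The homological equations are
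\begin{equation}\label{hom}
\mathcal LT=P^{\rm nor}+P^{\rm non}.
\end{equation}

The part $P^{\rm res}$ is not removed. It is controlled by the following lemma, which is proved in Section 4.

\begin{lem}\label{select}
Assume \eqref{hyp}. Call $Q'$ \emph{good} if $\|P^{\rm res}\|_{k+1}\le\frac12\rho'^\alpha$. The cells $Q'\subset Q$ which are not good have total measure at most $\kappa^{\sigma/2}\operatorname{meas}Q$.
\end{lem}

\subsection{The solvability of the homological equations}

Within one step we use two auxiliary norms.
\begin{itemize}
\item $\|\cdot\|_\circ$ is computed on $\cO_{2\rho'}(Q')$, with the weights of step $k$.
\item $\|\cdot\|_\bullet$ is computed on $\cO_{\rho'}(Q')$, with the weights of step $k$ except that $R_k$ is replaced by $R_{k+1}$.
\end{itemize}
In both cases the norm of a pair $(X,Y)$ is $\|X\|+\rho'^{-p}\|Y\|$. Thus
\begin{equation}\label{circ}
\|P\|_\bullet\le\|P\|_\circ\le\kappa^{-p}\rho^\alpha .
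\end{equation}
Replacing $R_k$ by $R_{k+1}$ multiplies the size of an atom with $\deg m=d$ by at most $e^{-cd/(k+2)^2}$. In particular
\begin{equation}\label{high}
\|P^{\rm hi}\|_\bullet\le\rho\|P\|_\circ .
\end{equation}

\begin{lem}\label{solve}
There is a generator $T=(F,G)$ solving \eqref{hom}, made of atoms with $\deg m\le K$, such that
\[
\|G\|_\circ\le3\|P\|_\circ,\qquad \|T\|_\circ\le g:=4\rho^{\sigma-\tau}.
\]
\end{lem}

\begin{proof}
Put $G=G^1+G^2$, and define $G^1$, $G^2$, $F$ by
\[
D_0G^1_a=Y_a^{\rm non},\qquad G^2_az_a=-X_a^{\rm nor},\qquad (D_0-\lambda_a)F_a=X_a^{\rm non}+G^1_az_a .
\]
The first and third equations are solved by dividing each row by $\ell_a\cdot\lambda$. Every monomial of $X_a^{\rm nor}$ is $z_a$ times a monomial with $\ell=0$. So $G^2$ is well defined and $D_0G^2=0$, and \eqref{hom} holds. The symmetries of a generator follow from (R), because $D_0$ anticommutes with $*$. Condition (M) is clear.

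On $\cO_{2\rho'}(Q')$ the divisors have modulus at least $5K\rho'-4K\rho'\ge\rho'$. Hence
\[
\|G^1\|_\circ\le\rho'^{-p}\|Y\|_\circ,\qquad \|F\|_\circ\le\rho'^{-p}(\|X\|_\circ+\|G^1\|_\circ)\le\rho'^{-p}\|P\|_\circ .
\]

To estimate $G^2$, consider the rows with $\ell_a=0$ in an atom of $X$. If $\ell(m)=0$, they have $\phi(a)=a$ and form a diagonal atom. If $\ell(m)\ne0$, the equation $\ell(m)=e_a+e_{-\phi(a)}$ leaves at most two rows. Each of them is a diagonal atom with one row and with monomial $mz_{\phi(a)}/z_a$. By \eqref{chi}, its size is at most that of the original atom. Thus $\|G^2\|_\circ\le2\|X\|_\circ$.

Finally, \eqref{circ} gives $\|T\|_\circ\le4\rho'^{-p}\|P\|_\circ\le4\rho^\sigma\kappa^{-2p}\le g$.
\end{proof}

\subsection{The new perturbation $P_+$}

\begin{lem}\label{calc}
Let $T$ be as in Lemma \ref{solve}, and let $S$ be a perturbation. Then $D_ST$, $S\circ\Phi$ and $(GF,0)$ are perturbations, and
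\[
\|D_ST\|_\bullet\le CKg\|S\|_\bullet,\qquad \|S\circ\Phi-S\|_\bullet\le CKg\|S\|_\circ,\qquad \|GF\|_\bullet\le3g\|P\|_\circ .
\]
\end{lem}

\begin{proof}
Condition (R) holds because $D_S$ anticommutes with $*$ and composition with $\Phi$ commutes with $*$. Condition (M) holds because monomials are only multiplied by even monomials, or have a factor $z_j$ replaced by a monomial satisfying (M) for the index $j$.

For the estimates we consider three operations on an atom $(c,\phi,m)$.

(a) \emph{Replace $z_{\phi(a)}$ by $F_{\phi(a)}$.} Each atom $(c',\phi',m')$ of $F$ produces an atom with coefficients $c''_a=c_ac'_{\phi(a)}$, injective map $\phi'\circ\phi$ and monomial $mm'$. By \eqref{chi}, $\tilde c''_a\le\tilde c_a\tilde c'_{\phi(a)}$. If the first atom is diagonal, we bound $\tilde c_a$ by its supremum. Otherwise we bound $\tilde c'_{\phi(a)}$ by its supremum. In both cases $[c'']\le[c][c']$. So the total size is multiplied by at most $\|F\|$.

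(b) \emph{Replace one factor $z_j$ of $m$ by $F_j$.} Each atom of $F$ having $j$ as a row produces the atom $(c_ac'_j,\ \phi,\ mm'z_{\phi'(j)}/z_j)$. By \eqref{chi}, $|c'_j|v_{\phi'(j)}/v_j\le\tilde c'_j$. Again the total size is multiplied by at most $\|F\|$.

(c) \emph{Replace $c_a$ by $\frac1{q!}d^qc_a[G,\dots,G]$.} Regard the coefficients of an atom $(c^i,\mathrm{id},m^i)$ of $G$ as a holomorphic map $c^i$ into $\ell^\infty$; then $\|c^i\|_\infty^p\le[c^i]$. Any $q$ such atoms produce an atom with map $\phi$ and monomial $mm^1\cdots m^q$. By the Cauchy estimate and polarization, its coefficients satisfy
\[
\Bigl|\frac1{q!}d^qc_a[c^1,\dots,c^q]\Bigr|\le\Bigl(\frac e{\rho'}\Bigr)^q\sup_{\cO_{2\rho'}(Q')}|c_a|\ \prod_i\|c^i\|_\infty\qquad\text{on }\cO_{\rho'}(Q').
\]
So the total size is multiplied by at most $(C\rho'^{-p}\|G\|)^q$.

Operations (b) and (c) preserve diagonal atoms, and only these two are applied to second components.

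To compute $D_ST$ we apply to each atom of $T$, with $S$ in place of $(F,G)$, operation (a) at most once, operation (b) at most $K$ times, and operation (c) with $q=1$. This gives the first estimate. The third follows by applying (a) to $(G_az_a)_a$.

For the second, take an atom of $S$ with $\deg m=d$ and expand
\[
c_a(w+G)\,m(z+F)\,(z_{\phi(a)}+F_{\phi(a)}).
\]
The terms other than the atom itself have total $\bullet$-size at most
\[
e^{-cd/(k+2)^2}\bigl((1+Cg)^{d+2}-1\bigr)\le Cg(k+2)^2\le CKg
\]
times its $\circ$-size. Here we used that $g(k+2)^2$ is small.
\end{proof}

By \eqref{hom}, equation \eqref{conj} becomes
\[
P_++D_{P_+}T=P^{\rm res}+P^{\rm hi}+(P\circ\Phi-P)+(GF,0).
\]
The map $S\mapsto D_ST$ is linear and $CKg\le1/2$. So a Neumann series solves this equation in the class of perturbations. By Lemma \ref{calc} and \eqref{high},
\begin{equation}\label{new}
P_+=P^{\rm res}+P^{\rm err},\qquad \|P^{\rm err}\|_\bullet\le CKg\|P\|_\circ .
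\end{equation}

\subsection{Iteration and convergence}

\begin{lem}\label{iter}
If \eqref{hyp} holds and $Q'$ is good, then $\|P_+\|_{k+1}\le\rho'^\alpha$.
\end{lem}

\begin{proof}
The last assertion of Lemma \ref{rows} below gives $\|S\|_{k+1}\le C\kappa^{-3\sigma}\|S\|_\bullet$ for every $S$. By \eqref{circ} and \eqref{new},
\[
\|P^{\rm err}\|_{k+1}\le CK\kappa^{-3\sigma-p}\rho^{\alpha+\sigma-\tau}\le CK\rho^{\alpha+\sigma-2\tau}\le\tfrac12\rho^{\alpha(1+\tau)},
\]
since $\sigma=8\tau$. The same bound holds for $P^{\rm res}$ because $Q'$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kam}]
Start with $P_0=P$ on each cell of level $0$. At each step keep only the good subcells, and apply Lemma \ref{iter} on each of them. Let $\Pi'$ be the set of points which are never discarded. By Lemma \ref{select},
\[
\operatorname{meas}(\Pi\setminus\Pi')\le\sum_k\kappa_k^{\sigma/2}\le\rho_0^{\sigma\tau/4}.
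\]
Fix $\omega\in\Pi'$ and a profile $b$. The cells containing $\omega$ provide perturbations $P_k=(X_k,Y_k)$ and maps $\Phi_k=\mathrm{id}+(F_k,G_k)$. We call \eqref{sys} with perturbation $P_k$ the $k$-th system.

\emph{Convergence.} Put $|(z,w)|_k=\max(\|z\|_b,\|w\|_\infty/\rho_k)$ and
\[
\cD_k=\{\|z\|_b<2+2^{-k},\ \|w-\omega\|_\infty<\rho_k/2\}.
\]
Let $\|z\|_b<4$. Lemmas \ref{eval} and \ref{solve} give, for $\|w-\omega\|_\infty<\rho_{k+1}$,
\begin{equation}\label{FG}
\|F_k\|_b\le\rho_k^\sigma\|z\|_b^3,\qquad |G_{k,n}|\le\rho_k^\sigma\|z\|_b^2\min(\rho_{k+1},1/n).
\end{equation}
Since $\alpha/p\ge1+2\tau$, we also have, for $\|w-\omega\|_\infty<\rho_k$,
\begin{equation}\label{XY}
\|X_k\|_b\le C\rho_{k+1},\qquad \|Y_k\|_\infty\le C\rho_{k+1}^2 .
\end{equation}

By \eqref{FG}, $\Phi_k(\cD_{k+1})\subset\cD_k$. By the Cauchy estimate, $d\Phi_k-\mathrm{id}$ has norm at most $C\rho_k^\sigma$ for $|\cdot|_{k+1}$ on $\cD_{k+1}$. Note that $|\cdot|_k\le|\cdot|_{k+1}\le\kappa_k^{-1}|\cdot|_k$. Hence $\Phi_{k,l}=\Phi_k\circ\dots\circ\Phi_{l-1}:\cD_l\to\cD_k$ satisfies
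\begin{equation}\label{der}
|d\Phi_{k,l}\,x|_k\le2|x|_l,\qquad |(d\Phi_{k,l})^{-1}x|_l\le2(\rho_k/\rho_l)|x|_k .
\end{equation}
As $\cD_l$ is convex, $|\Phi_{k,l+1}-\Phi_{k,l}|_k\le C\rho_l^\sigma$ on $\cD_{l+1}$. Therefore
\[
\Gamma_k(\zeta)=\lim_{l\to\infty}\Phi_{k,l}(\zeta,\omega)
\]
exists uniformly for $\|\zeta\|_b<2$. It lies within $C\rho_k^\sigma$ of $(\zeta,\omega)$ in $|\cdot|_k$, hence in $\cD_k$, and $\Gamma_0=\Phi_{0,k}\circ\Gamma_k$. Set $(U,W)=\Gamma_0$. Summing \eqref{FG} gives the estimates in (1). Continuity follows from Lemma \ref{eval} and uniform convergence.

\emph{Invariance.} The map $\Phi_k$ takes solutions of the $(k+1)$-th system in $\cD_{k+1}$ to solutions of the $k$-th system. Indeed, along such a solution $w(t)$ is $C^1$ in $\ell^\infty$, by Lemma \ref{eval}. The series for $F_{k,a}$ and $G_{k,a}$ may be differentiated term by term, since the differentiated series converge absolutely and uniformly by \eqref{hom} and Lemma \ref{calc}. The claim then follows from \eqref{conj}.

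Fix a real $\zeta$ and $t_0>0$. In the frame rotating with the frequencies $\lambda_a(\omega)$, the $l$-th vector field and its Lipschitz constant on $\cD_l$ are at most $C\rho_l$ for $|\cdot|_l$, by \eqref{XY}. Picard iteration shows that, for large $l$, the solution starting at $(\zeta,\omega)$ exists for $|t|\le t_0$ and stays within $Ct_0\rho_l$ of $(\zeta(t),\omega)$. By \eqref{der}, its image under $\Phi_{k,l}$ converges uniformly to $\Gamma_k(\zeta(t))$ as $l\to\infty$. Passing to the limit in the integral equations, we find that $\Gamma_k(\zeta(t))$ is a real solution of the $k$-th system. For $k=0$ this is (2).

\emph{Linear stability.} Given $t$, let $k\ge0$ be the least index with $|t|\le1/\rho_{k+1}$. Then $1/\rho_k\le\rho_0^{-1}+|t|$. Solutions depend holomorphically on their initial data, so $d\Phi_{0,k}$ conjugates the linearized flows along $\Gamma_k(\zeta(\cdot))$ and $\Gamma_0(\zeta(\cdot))$.

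Take a linearized solution of the original system with $\|\delta z(0)\|_b=1$ and $\delta w(0)=0$. Let $x=(x^z,x^w)$ be the corresponding linearized solution of the $k$-th system. By \eqref{der}, $|x(0)|_k\le2/\rho_k$, and so $|x(0)|_{k+1}\le2/\rho_{k+1}$. The equations for $x$ are
\[
\dot x^z_a=\ii\bigl(\lambda_a(w)x^z_a+z_ax^w_a+dX_{k,a}[x]\bigr),\qquad \dot x^w=\ii\,dY_k[x].
\]
The numbers $\lambda_a(w)$ are real, so the first term does not change $|x^z_a|$. By \eqref{XY} and the Cauchy estimate, the other terms form an operator of norm at most $C\rho_{k+1}$ for $|\cdot|_{k+1}$. Gronwall's inequality gives $|x|_{k+1}\le C/\rho_{k+1}$ up to time $t$. Thus $\|x^w\|_\infty\le C$, and these other terms are bounded by $C$ in the first equation. Integrating it, we obtain $\|x^z(t)\|_b\le2/\rho_k+C|t|$. Hence $|x(t)|_k\le C(1/\rho_k+|t|)$, and (3) follows from \eqref{der}.
\end{proof}

\section{Application to the nonlinear wave equation}

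Write $f(u)=\sum_q f_qu^q$, where $q\ge3$ is odd. Given a real $w$, put $V_n=(n+w_n)^2-n^2$, so that $\mu_n=\lambda_n(w)$. For a small $\epsilon_0>0$ we use the rescaled coordinates
\[
z_a=\epsilon_0^{-1}\bigl(u_{|a|}-\ii\dot u_{|a|}/\lambda_a\bigr),\qquad u_n=\tfrac{\epsilon_0}2(z_n+z_{-n}).
\]
Then \eqref{nlw} is the system \eqref{sys} with $Y=0$, where $\epsilon_0\lambda_aX_a$ is the $|a|$-th sine coefficient of $f(u)$. Explicitly,
\[
X_a=\frac1{\lambda_a}\sum_qf_q\epsilon_0^{q-1}(2\ii)^{1-q}2^{-q}\sum_{j_1+\dots+j_q=|a|}\ \prod_{i=1}^q\operatorname{sgn}(j_i)\,(z_{j_i}+z_{-j_i}),
\]
with $j_i\in\Z$. The coefficients are real for real $w$, and (R) and (M) hold.

We decompose $X$ into atoms. Fix $q$, the sign of $a$, a choice of $z_{j_i}$ or $z_{-j_i}$ in each factor, the first position $i_0$ at which $|j_i|$ is maximal, and the indices $j_i$ with $i\ne i_0$. The corresponding terms form an atom. Its monomial $m$ is the product of the factors with $i\ne i_0$, and
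\[
\phi(a)=\pm\Bigl(|a|-\sum_{i\ne i_0}j_i\Bigr).
\]
This map is injective on rows of a fixed sign, and $|a|\le q|\phi(a)|$. On $\cO_{\rho_0}(\Pi)$ we have $|\lambda_a|\ge|a|/2\ge h_a/2$. Hence $\tilde c_a\le2q^s|f_q|\epsilon_0^{q-1}$. At step $0$ we have $v_j\le5|j|^{\beta-s}$, so $\sum_jv_j^p\le C$ by \eqref{summ}. Therefore, for small $\epsilon_0$,
\[
\|P\|_0\le N_0^{1/2}\sum_qq\,2^{q+1}\bigl(2q^s|f_q|\epsilon_0^{q-1}\bigr)^pC^{q-1}\le C(f)N_0^{1/2}\epsilon_0^{2p}.
\]
Given $\rho_0$, we fix $\epsilon_0$ so small that this is at most $\rho_0^\alpha$. Then Theorem \ref{kam} applies.

\begin{proof}[Proof of Theorem \ref{general}]
For fixed $s$, the union of the sets $\Pi'$ over a sequence $\rho_0\to0$ has full measure. Let $\Pi_*$ be the intersection of these unions over all rational $s>5/2$, with the null set removed on which the numbers $n+\omega_n$ are rationally dependent.

It suffices to treat rational $s$. Indeed, for $s'<s$, a profile of exponent $s$ is comparable, within a factor $2^{s-s'}$, to the profile of exponent $s'$ defined by $\psi(x)+(s-s')\ln(1+x)$.

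Let $\omega\in\Pi_*$, and choose $\rho_0$ with $\omega\in\Pi'$. Put $\zeta_{\pm n}(\theta)=\epsilon_0^{-1}\xi_ne^{\pm\ii\theta_n}$, so that $\|\zeta(\theta)\|_b=\epsilon/\epsilon_0$. Since $Y=0$, each continuous function $\theta\mapsto W_n(\zeta(\theta))$ is invariant under $\theta\mapsto\theta+\lambda(\omega)t$. This flow is minimal by Kronecker's theorem, so $W(\zeta(\theta))$ is a real constant $w$. Put $V_n=(n+w_n)^2-n^2$. Theorem \ref{kam}(1) gives $|V_n-2n\omega_n-\omega_n^2|\le C\epsilon^2$.

Define the torus, in the coordinates of Section 1, by $z_n(\theta)=\epsilon_0U_n(\zeta(\theta))$. The required estimate and the invariance follow from Theorem \ref{kam}(1) and (2). The coordinates are continuous and $O(n^{-s})$, so the map is continuous into $H^1_0\times L^2$. By the Cauchy estimate, $\|dU-\mathrm{id}\|\le1/2$ on a small ball, so $U$ is injective there. Since all $\xi_n>0$, the parametrization is injective when $\epsilon_*$ is small. Finally, the linearization of \eqref{nlw} at fixed $V$ is that of \eqref{sys} with $\delta w=0$. So linear stability is Theorem \ref{kam}(3).
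\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{general} with $s=(M+1)/2$, $\psi=0$ and
\[
\xi_n=\epsilon\bigl(2n^{-M}/(n+\omega_n)\bigr)^{1/2}.
\]
Then $\xi_n$ is comparable to $\epsilon b_n$, so $|z_n|=\xi_n(1+O(\epsilon^2))$. Also $\mu_n=(n+\omega_n)(1+O(\epsilon^2))$. This gives (1), and (2) and (3) are immediate.
\end{proof}

\section{Measure estimate and a technical lemma}

We keep the notation of Section 2.2. Let $[c]'$ and $|m|'$ denote $[c]$ and $|m|$ at step $k+1$, computed on any smaller domain. The weights $v_a$ and $h_a$ do not increase with $k$. Call an index $j$ \emph{outer} if $|j|>1/\rho$. For an outer index, the weight $v_j$ is multiplied by at most $\rho_k^\beta/\rho_{k-1}^\beta=\kappa^{\beta/(1+\tau)}$. Hence
\begin{equation}\label{outer}
|m|'^p\le\kappa^{r(1/4+\sigma)/(1+\tau)}|m|^p\qquad\text{if $m$ has $r$ outer factors}.
\end{equation}

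\begin{lem}\label{rows}
The rows of a non-diagonal atom can be split into two sets $A_0$ and $A_1$, independent of $Q'$, such that $|a|>N$ and $|\phi(a)|>N$ on $A_1$, and
\[
\sum_{a\in A_0}\tilde c_a^{\,2p}\le10[c]^2,\qquad [c|_{A_1}]'\le C\kappa^{-2\sigma(1+\tau)}[c].
\]
Consequently every atom satisfies $[c]'\le C\kappa^{-2\sigma(1+\tau)}[c]$.
\end{lem}

\begin{proof}
Let $A_0$ consist of the rows with $|a|\le N$, or $|\phi(a)|\le N$, or $\tilde c_a^{\,2p}>2[c]^2/N$. There are at most $2N$ rows of the first kind, and at most $2N$ of the second kind since $\phi$ is injective. By the definition of $[c]$, there are fewer than $N$ of the third kind. So $A_0$ is covered by ten sets of cardinality at most $N$, which gives the first bound.

On the remaining set $A_1$, the weight $h_a$ is multiplied by $\max(N/|a|,N/N')$. Since $2p<1$, we get
\[
\bigl([c|_{A_1}]'\bigr)^2\le\frac{2[c]^2}N\Bigl(N'\Bigl(\frac N{N'}\Bigr)^{2p}+2\sum_{n\le N'}\Bigl(\frac Nn\Bigr)^{2p}\Bigr)\le C[c]^2\Bigl(\frac{N'}N\Bigr)^{1-2p}.
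\]
Now $N'/N=\kappa^{-(1+\tau)}$ and $1-2p=4\sigma$, which gives the second bound. The last assertion follows for non-diagonal atoms. For diagonal ones, $[c]'\le[c]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{select}]
Choose $Q'\subset Q$ at random, with probability proportional to its measure. We begin with two observations about integer vectors $\ell$ with $|\ell|_1\le2K$.

(i) Suppose that $\ell_n\ne0$ for some $n\le1/\rho$. Then the event
\[
\mathcal B(\ell):\qquad \operatorname{dist}(\ell\cdot w,\mathbb Z)\le(7+2\gamma_1)K\rho'\quad\text{for all }w\in Q'
\]
has probability at most $CK\kappa$. To see this, fix all coordinates except $w_n$. This coordinate ranges over an interval of length between $c\rho$ and $\rho$. On it, $\ell\cdot w$ has slope at least $1$ in modulus and varies by less than $1/2$. So the inequality holds on a set of length at most $CK\rho'$, and Fubini's theorem gives the claim.

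If $\ell$ is resonant for $Q'$, then $|\ell\cdot\lambda|\le7K\rho'$ on $Q'$, and so $\mathcal B(\ell)$ occurs.

(ii) If $\ell$ is supported on outer indices and $|\ell|_1=2$, then $\ell$ is never resonant. Indeed, $\ell\cdot\lambda=\lambda_a-\lambda_{a'}$ with $a\ne a'$ both outer, and this has modulus at least $1-2\gamma_1\rho\ge1/2$ on $Q$.

Recall that $|\ell_a|_1$ is even. By (ii), a resonant $\ell_a$ whose outer entries have total modulus at most $3$ must have a nonzero entry of index $n\le1/\rho$. So (i) applies to it.

Fix a decomposition of $P$ on $\cO_\rho(Q)$ which realizes $\|P\|_k$ within a factor $2$. It does not depend on $Q'$. Restricting the atoms with $\deg m\le K$ to their resonant rows gives a decomposition of $P^{\rm res}$. We estimate the expected new size of each restricted atom, relative to the size of the original one.

\textbf{Case 1.} \emph{The atom is diagonal.} Then $\ell_a=\ell(m)$ for all rows, and $[c]'\le[c]$. If $m$ has at least four outer factors, \eqref{outer} gives the factor $\kappa$. Otherwise the atom has resonant rows with probability at most $CK\kappa$. For the atoms of $Y$, the change of the prefactor from $\rho^{-p}$ to $\rho'^{-p}$ costs $\kappa^{-p}$. In all cases the factor is at most $CK\kappa^{1/2}$.

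\textbf{Case 2.} \emph{The atom is not diagonal, and $m$ has at least two outer factors.} By \eqref{outer} and Lemma \ref{rows}, the size is multiplied by at most
\[
C\kappa^{(1/2+2\sigma)/(1+\tau)-2\sigma(1+\tau)}\le C\kappa^{1/2-\tau}.
\]

\textbf{Case 3.} \emph{The atom is not diagonal, and $m$ has at most one outer factor.} Then the outer entries of each $\ell_a$ have total modulus at most $3$. So each row is resonant with probability at most $CK\kappa$. Split the rows as in Lemma \ref{rows}. By Jensen's inequality,
\[
\mathbb E\Bigl(\sum_{a\in A_0,\ \ell_a\text{ resonant}}\tilde c_a^{\,2p}\Bigr)^{1/2}\le C(K\kappa)^{1/2}[c].
\]
Suppose next that some row $a\in A_1$ is resonant. Then $\ell_a$ has a nonzero entry of index $n\le1/\rho$. As $a$ and $\phi(a)$ are outer, the same is true of $\ell(m)$. Moreover
\[
\ell_a\cdot\lambda\equiv\ell(m)\cdot w+w_{\phi(a)}-w_a\pmod 1,\qquad |w_a|,\ |w_{\phi(a)}|\le\gamma_1/N=\gamma_1\rho'.
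\]
So $\mathcal B(\ell(m))$ occurs, and this event does not depend on the row. By (i) and Lemma \ref{rows}, the rows of $A_1$ contribute at most $CK\kappa^{1-2\sigma(1+\tau)}[c]\le CK\kappa^{1/2}[c]$ in expectation.

Summing over the atoms and using \eqref{hyp}, we obtain
\[
\mathbb E\,\|P^{\rm res}\|_{k+1}\le CK\kappa^{1/2-\tau}\rho^\alpha=CK\kappa^{\sigma-\tau}\rho'^\alpha .
\]
By Markov's inequality, $Q'$ fails to be good with probability at most $CK\kappa^{\sigma-\tau}\le\kappa^{\sigma/2}$.
\end{proof}

\end{document}
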